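\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\newcommand{\e}{\mathbf e}
\newcommand{\n}{\mathbf n}

\begin{document}

\title[Order-one transport by MRI]{Order-one angular momentum transport by the magneto-rotational instability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The magneto-rotational instability (MRI) is expected to move angular momentum outwards in accretion disks even when the magnetic field and the viscosity are very small. We prove that it can do so by an amount independent of both. For every analytic rotation law in an annulus whose angular velocity decreases somewhere, including the Keplerian one, we construct smooth solutions of ideal MHD that start arbitrarily close to the unmagnetized flow. In logarithmic time they acquire a magnetic field of order one and carry angular momentum of order one outwards. For Taylor--Couette flow with no-slip walls the same holds as viscosity and resistivity vanish, and the dissipated energy stays bounded below. If the angular velocity is nondecreasing, axisymmetric ideal perturbations grow at most linearly. The Velikhov--Chandrasekhar criterion is therefore sharp for the nonlinear dynamics near zero magnetic field, although the linearized equations there do not detect it.
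\end{abstract}

\maketitle

\section{Introduction}

We study the incompressible magneto-hydrodynamic (MHD) equations
\begin{equation}\label{mhd}
\begin{cases}
\partial_tv+v\cdot\nabla v+\nabla p=H\cdot\nabla H+\nu\Delta v,\\
\partial_tH+v\cdot\nabla H=H\cdot\nabla v+\eta\Delta H,\\
\dv v=\dv H=0
\end{cases}
\end{equation}
in $\Omega=\{R_1<r<R_2,\ z\in\mathbb T_{2\pi}\}$, where $(r,\theta,z)$ are cylindrical coordinates and $0<R_1<R_2<\infty$. The unknowns are the velocity $v$, the magnetic field $H$ and the total pressure $p$. The steady state is a rotating flow in a weak vertical field,
\begin{equation}\label{steady}
v_0=r\omega(r)\e_\theta,\qquad H_0=\epsilon b(r)\e_z,
\end{equation}
with $\omega,b\in C^\infty[R_1,R_2]$ and $\omega>0$. We treat two cases.
\begin{itemize}
\item[(I)] \emph{Ideal case.} Here $\nu=\eta=0$, $v\cdot\n=H\cdot\n=0$ on $\partial\Omega$, and $\omega,b$ are arbitrary.
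\item[(D)] \emph{Dissipative case.} Here $\nu,\eta>0$, and the walls are no-slip and perfectly conducting: $v=v_0$, $H\cdot\n=0$ and $\curl H\times\n=0$ on $\partial\Omega$. The steady state is the Taylor--Couette flow $\omega=\omega_1+\omega_2r^{-2}$ with $b=1$.
\end{itemize}

Without a magnetic field, $v_0$ is stable to axisymmetric perturbations under Rayleigh's condition $\partial_r(r^4\omega^2)>0$. The Keplerian law $\omega=r^{-3/2}$ satisfies it. Yet accretion disks transport angular momentum much faster than their viscosity allows, and the theory of Shakura and Sunyaev \cite{SS} postulates a stress that does not depend on the viscosity. Velikhov \cite{Ve} and Chandrasekhar \cite{Ch} found that a weak vertical field makes the flow linearly unstable as soon as
\begin{equation}\label{VC}
\partial_r(\omega^2)(r_0)<0\quad\text{for some }r_0\in(R_1,R_2).
\end{equation}
Balbus and Hawley \cite{BH91,BH98} proposed this magneto-rotational instability as the source of the stress. Their central observation was that the maximal growth rate does not tend to zero with $\epsilon$, while the wavelength of the fastest mode does. See \cite{GJ} for the linear problem in case (D).

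Lin, Wang and Wu \cite{LWW} developed the rigorous theory in case (I). For each fixed $\epsilon$ they found the sharp linear criterion, and deduced from it conditional nonlinear stability and nonlinear instability. Their instability theorem gives a departure from \eqref{steady} by a small amount that may depend on $\epsilon$. It leaves open whether any effect of MRI survives as $\epsilon\to0$. Navarro-Fern\'andez and Villringer \cite{NV} proved nonlinear instability of an unmagnetized three-dimensional Taylor--Couette flow at fixed positive diffusivities. Their mechanism is a slow dynamo, which is already present in the linearized equations.

There are physical reasons to doubt that a weak field can have a large effect directly. In the shearing box, MRI modes depending only on $z$, called channel modes, solve the nonlinear equations exactly. Goodman and Xu \cite{GX} showed that they are subject to parasitic instabilities, whose growth rate increases with the ratio of the channel amplitude to $\epsilon$. These are commonly taken to stop the growth at a moderate multiple of the seed field \cite{PG}. Moreover, in a cylindrical disk the MRI modes are in general not nonlinear solutions \cite{LFF}.

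This paper addresses three questions. 1) Can MRI amplify an arbitrarily weak field to order one? 2) Can it transport angular momentum and dissipate energy in amounts independent of $\epsilon$, $\nu$ and $\eta$? 3) Is \eqref{VC} the sharp condition for this? The main theorem answers the first two. Its solutions are smooth in case (I) and strong in case (D).

\begin{theorem}[Order-one effects of MRI]\label{main}
Assume that \eqref{VC} holds, that $\omega,b$ are real analytic near $r_0$, and that $b(r_0)\ne0$. Fix $M\ge2$. There are constants $c_0,C_0>0$, an open interval $I_0\ni r_0$, and for every integer $s\ge0$ a number $\epsilon_s>0$, with the following property. Let
\[
0<\epsilon\le\epsilon_s,\qquad \exp(-\epsilon^{-1/3})\le\delta\le\epsilon,
\]
and in case \textup{(D)} let $\epsilon^M\le\nu,\eta\le M\epsilon^2$. Then \eqref{mhd} has an axisymmetric solution on an interval $[0,T]$ with $T\le C_0(s+2)|\ln\delta|$, whose initial data are smooth, such that
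\[
\|(v-v_0,H-H_0)(0)\|_{H^s}\le\delta,\qquad \sup_{0\le t\le T}\|(v,H)(t)\|_{L^2}\le C_0,
\]
and the following hold.

i) \textup{(Amplification)} $\|H(T)\|_{L^2}\ge c_0$ and $\|v(T)-v_0\|_{L^2}\ge c_0$.

ii) \textup{(Outward transport)} For every $r_*\in I_0$,
\[
\int_{\{r>r_*\}}r\big(v_\theta(T)-v_\theta(0)\big)dx\ge c_0,\qquad
\int_{\{r<r_*\}}r\big(v_\theta(T)-v_\theta(0)\big)dx\le-c_0 .
\]

iii) \textup{(Small scales)} Both $\int_0^T\|\nabla v\|_{L^2}^2dt$ and $\int_0^T\|\nabla H\|_{L^2}^2dt$ are at least $c_0\epsilon^{-2}$.
\end{theorem}

Since $c_0$ does not depend on $\epsilon$, the seed field can be counted as part of the perturbation.

\begin{corollary}[Instability of the unmagnetized flow]\label{cor1}
In case \textup{(I)}, assume \eqref{VC} with $\omega$ analytic near $r_0$, as for the Keplerian flow. There is $c_0>0$ such that for every $s$ and every small $\delta>0$, some smooth axisymmetric solution with
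\[
\|v(0)-v_0\|_{H^s}+\|H(0)\|_{H^s}\le\delta
\]
satisfies i) and ii) at a time $T=O(|\ln\delta|)$. The field $H(0)$ can be chosen to vanish near the walls and to have zero net vertical flux.
\end{corollary}

Under Rayleigh's condition, the equations linearized at $(v_0,0)$ have no exponentially growing axisymmetric solution (Remark \ref{rem1}). So this instability of $(v_0,0)$ is purely nonlinear.

\begin{corollary}[Anomalous dissipation]\label{cor2}
In case \textup{(D)}, let $\omega_2>0$, and fix $M\ge2$ and $s$. Suppose that $\kappa=\max(\nu,\eta)$ is small and $\min(\nu,\eta)\ge\kappa^{M/2}$. Then there is a solution with smooth data at distance $O(\kappa^{1/2})$ from $(v_0,0)$ in $H^s$, and with energy bounded uniformly in $\nu,\eta$, which satisfies i), ii) and
\[
\int_0^T\big(\nu\|\nabla v\|_{L^2}^2+\eta\|\nabla H\|_{L^2}^2\big)dt\ge c_0
\]
for some $T=O(|\ln\kappa|)$. The constant $c_0>0$ is independent of $\nu,\eta$ and $s$.
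\end{corollary}

This includes the quasi-Keplerian flows $\omega_1,\omega_2>0$. There is no body force, and in the same time the laminar flow dissipates only $O(\nu|\ln\kappa|)$. The logarithm is necessary for i), by Remark \ref{rem2}. The next theorem answers the third question.

\begin{theorem}[Sharpness of the criterion]\label{converse}
In case \textup{(I)}, assume that $\partial_r(\omega^2)\ge0$ on $[R_1,R_2]$. Then every smooth axisymmetric solution satisfies, as long as it exists,
\[
\|(v-v_0,H)(t)\|_{L^2}\le C\big(\|(v-v_0,H)(0)\|_{L^2}+t\|H_r(0)\|_{L^2}\big),
\]
where $C$ depends only on $\omega,R_1,R_2$.
\end{theorem}

For analytic $\omega$ we thus have a dichotomy for axisymmetric perturbations of $(v_0,0)$ of size $\delta$. If \eqref{VC} holds, some reach order one in time $O(|\ln\delta|)$. If it fails, none does so before time $c/\delta$.

We now describe the proof of Theorem \ref{main}. The growing perturbation has vertical wavelength $h\sim\epsilon$ and must reach a fixed size $\sigma$. Its gradient is then of order $\sigma/h$, and energy estimates amplify errors by $e^{C\sigma/h}$. This loss reflects the parasitic instabilities. No expansion of finite order, of the kind used in \cite{Gr,LWW}, is accurate enough to absorb it.

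Step 1: We start from a channel mode whose amplitude is supported in a short interval $I=\{\rho(r)>0\}$, and solve the equations to all orders in $\sigma$ and $h$. The radius of analyticity at the point $r$ is $\rho(r)$. The series in $\sigma$ converges, and the series in $h$ is an analytic symbol.

Step 2: We truncate the series in $h$ at an order proportional to $\rho(r)/h$. The result vanishes near the walls, so no boundary layers appear. It solves \eqref{mhd} up to an error $e^{-c/\sqrt h}e^{-\lambda\rho(r)/h}$.

Step 3: Near the ends of $I$ this bound is much larger than $e^{-C\sigma/h}$, but there the shear, which is $O(\sigma\rho/h)$, is also weak. We estimate vorticity and current with a weight that decreases in time from about $e^{\lambda\rho/h}$ to $1$. Its time derivative absorbs the shear at each radius.

Several tools come from earlier work. Summing all interactions of an unstable mode in analytic norms follows Grenier and Nguyen \cite{GN}; see \cite{Bi} for plasma columns. The norms combine the formal norms of Boutet de Monvel and Kr\'ee \cite{BK} with Nagumo's weights, as presented in \cite{Wa}. Exponentially weighted vorticity estimates were used by Maekawa \cite{Ma} for the inviscid limit. The functional behind Theorem \ref{converse} adapts the energy-Casimir functional of \cite{LWW}, with a Lagrangian label in place of the magnetic potential.

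Theorem \ref{main} is an existence result. Its data are chosen to excite the parasitic modes only exponentially weakly, and $c_0$ is small and not explicit. It makes no claim about typical data or about turbulence after time $T$. It also does not let $\delta$ tend to zero with $\epsilon$ fixed.

Section \ref{S2} constructs the formal solution. Section \ref{S3} turns it into an exact one and proves Theorem \ref{main} and the corollaries. Section \ref{S4} proves Theorem \ref{converse} and compares the results with linear theory.

\medskip\noindent\textbf{Notation.} A bar denotes the average in $z$, and $\|\cdot\|$ is the norm of $L^2(\Omega)$. For a field $f$ on $\Omega$ we use the pointwise quantity $|f|_k=\sum_{|\alpha|\le k}|(h\partial_x)^\alpha f|$, with Cartesian derivatives. Three small parameters $\ell,\sigma,h$ are chosen in this order. Constants $c,C>0$ never depend on $\sigma,h,\nu,\eta$ or $T$. In Section \ref{S2} they do not depend on $\ell$ either.

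\section{Formal solutions with short vertical wavelength}\label{S2}

\subsection{The axisymmetric perturbation equations}
Let $1/h$ be an integer, and put
\[
Z=\frac zh,\quad K=\frac\epsilon h,\quad \beta=Kb,\quad \hat\nu=\frac{\nu}{h^2},\quad\hat\eta=\frac\eta{h^2},\quad D=\partial_r+\frac1r,\quad \Delta_h=\partial_Z^2+h^2\partial_rD .
\]
We look for $u=v-v_0$ and $B=H-H_0$ in the divergence-free form
\begin{equation}\label{pot}
u=\partial_Z\phi\,\e_r+u_\theta\e_\theta-hD\phi\,\e_z,\qquad
B=\partial_Z\psi\,\e_r+B_\theta\e_\theta-hD\psi\,\e_z .
\end{equation}
The unknown $U=(\phi,u_\theta,\psi,B_\theta)(t,r,Z)$ is $2\pi$-periodic in $Z$. We always take $\phi,B_\theta$ odd and $u_\theta,\psi$ even in $Z$. Write $X_\phi=\partial_Z\phi\,\partial_r-D\phi\,\partial_Z$, define $X_\psi$ likewise, and set
\[
F_r=X_\psi\partial_Z\psi-X_\phi\partial_Z\phi+\frac{u_\theta^2-B_\theta^2}r,\qquad
F_z=X_\phi(hD\phi)-X_\psi(hD\psi).
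\]
With $q$ the pressure perturbation, the radial and vertical momentum equations are $\mathcal M_r+\partial_rq=0$ and $\mathcal M_z+h^{-1}\partial_Zq=0$, where
\begin{align*}
\mathcal M_r&=(\partial_t-\hat\nu\Delta_h)\partial_Z\phi-2\omega u_\theta-\beta\partial_Z^2\psi-F_r,\\
\mathcal M_z&=-hD(\partial_t-\hat\nu\Delta_h)\phi+h\partial_Z(\beta D\psi-\beta'\psi)-F_z .
\end{align*}
Eliminating $q$ gives $\partial_Z\mathcal M_r-h\partial_r\mathcal M_z=0$, which is the first equation of the system
\begin{equation}\label{sys}
\left\{
\begin{aligned}
(\partial_t-\hat\nu\Delta_h)\Delta_h\phi&=\partial_Z\big[2\omega u_\theta+\beta\Delta_h\psi-h^2(\beta''-\beta'/r)\psi+F_r\big]-h\partial_rF_z,\\
(\partial_t-\hat\nu\Delta_h)u_\theta&=-(2\omega+r\omega')\partial_Z\phi+\beta\partial_ZB_\theta\\
&\qquad+X_\psi B_\theta-X_\phi u_\theta+(B_\theta\partial_Z\psi-u_\theta\partial_Z\phi)/r,\\
(\partial_t-\hat\eta\Delta_h)\psi&=\beta\partial_Z\phi+D\phi\,\partial_Z\psi-\partial_Z\phi\,D\psi,\\
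(\partial_t-\hat\eta\Delta_h)B_\theta&=r\omega'\partial_Z\psi+\beta\partial_Zu_\theta\\
&\qquad+X_\psi u_\theta-X_\phi B_\theta+(B_\theta\partial_Z\phi-u_\theta\partial_Z\psi)/r .
\end{aligned}\right.
\end{equation}
The radial and vertical induction equations follow from the third equation by applying $\partial_Z$ and $-hD$. The system respects the parities. In the rest of this section $h$ is a formal variable and $K,\hat\nu,\hat\eta$ are independent numerical parameters.

\subsection{The local dispersion relation}
Put $\omega_0=\omega(r_0)$, $\beta_0=Kb(r_0)$ and $S=-r_0\omega'(r_0)>0$. In the linear part of \eqref{sys}, set $h=0$ and freeze the coefficients at $r_0$. Call the result $\partial_tU=LU$. On the modes
\[
U=\big(x_1n^{-1}\sin nZ,\ x_2\cos nZ,\ x_3n^{-1}\cos nZ,\ -x_4\sin nZ\big),\qquad n\ge1,
\]
the operator $L$ acts by the matrix
\[
L_n=\begin{pmatrix}
-\hat\nu n^2&2\omega_0&-n\beta_0&0\\
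S-2\omega_0&-\hat\nu n^2&0&-n\beta_0\\
n\beta_0&0&-\hat\eta n^2&0\\
0&n\beta_0&-S&-\hat\eta n^2
\end{pmatrix}.
\]
On the averages $(\bar u_\theta,\bar\psi)$ it acts by $L_0=0$.

\begin{lemma}\label{local}
Let $\nu_*,\eta_*\ge0$. There are $K_0,\mu>0$ such that the following hold uniformly for $(K,\hat\nu,\hat\eta)$ near $(K_0,K_0^2\nu_*,K_0^2\eta_*)$ with $\hat\nu,\hat\eta\ge0$.

i) $L_1$ has an eigenvalue $\gamma\in(\mu,S/2]$ with a real unit eigenvector $\xi$, and
\begin{equation}\label{xi}
\xi_1\xi_2-\xi_3\xi_4\ge\gamma/S,\qquad |(\xi_1,\xi_2)|\ge c,\qquad|(\xi_3,\xi_4)|\ge c .
\end{equation}

ii) For $j\ge1$ and $0\le n\le j$, the operator $\partial_t-L_n$ has a right inverse of norm at most $C/j$ on the space of continuous functions with norm $\sup_{t\le0}e^{-j\mu t}|f(t)|$.
\end{lemma}

\begin{proof}
Direct computation gives, for $n\ge1$,
\begin{gather}
L_nx\cdot x\le S(x_1x_2-x_3x_4)\le\tfrac S2|x|^2,\label{num}\\
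\det(\gamma-L_1)=\big((\gamma+\hat\nu)(\gamma+\hat\eta)+\beta_0^2\big)^2+2\omega_0(2\omega_0-S)(\gamma+\hat\eta)^2-2\omega_0S\beta_0^2 .\label{det}
\end{gather}
At $\gamma=0$ and at the central parameters $(K_0,K_0^2\nu_*,K_0^2\eta_*)$, the determinant is $-2\omega_0Sb(r_0)^2K_0^2+O(K_0^4)$. Fix $K_0$ so that this is negative. Then choose $\mu>0$ such that, at the central parameters, $\det(\mu-L_1)<0$ and no number $j\mu$ with $j\ge1$ is the real part of an eigenvalue of any $L_n$. The second condition excludes only countably many $\mu$.

For nearby parameters $\det(\mu-L_1)$ is still negative, so there is a real eigenvalue $\gamma>\mu$. By \eqref{num}, $\gamma\le S(\xi_1\xi_2-\xi_3\xi_4)\le S/2$. Since $\beta_0\neq0$, the equation $L_1\xi=\gamma\xi$ shows that $|(\xi_1,\xi_2)|$ and $|(\xi_3,\xi_4)|$ are comparable. This proves i).

If $j\mu\ge S$, we use the right inverse $\int_{-\infty}^te^{(t-t')L_n}f(t')dt'$. By \eqref{num} its norm is at most $2/(j\mu)$. Finitely many pairs $(j,n)$ remain. For these we use
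\[
\int_{-\infty}^te^{(t-t')L_n}\Pi_-f(t')dt'-\int_t^0e^{(t-t')L_n}\Pi_+f(t')dt',
\]
where $\Pi_-$ and $\Pi_+$ are the spectral projections for the eigenvalues with real part less than and greater than $j\mu$. The spectral gap persists for nearby parameters, so the bound is uniform.
\end{proof}

\subsection{Spaces of analytic symbols}
For small $\ell\le1/10$, let
\[
I=(r_0-\ell,r_0+\ell),\qquad\rho(r)=\ell^2-(r-r_0)^2,\qquad a(r)=e^{-1/\rho(r)}\quad(r\in I).
\]
Note that $a\le\rho\le\ell^2$ on $I$. A \emph{symbol of degree $j$} is a formal series
\[
f=\sum_{m\ge0}h^mf_m,\qquad f_m=\sum_{|n|\le j}f_{m,n}(t,r)e^{inZ},
\]
where $f_m$ is real and all $\partial_r^\alpha f_{m,n}$ are continuous on $(-\infty,0]\times I$. For $r\in I$ and $0\le y<\rho(r)$, define
\[
[f]_{j,r,y}=\sum_{m,\alpha\ge0}\sum_{|n|\le j}\frac{\ell^my^{m+\alpha}}{(m+\alpha)!}\,\sup_{t\le0}e^{-j\mu t}|\partial_r^\alpha f_{m,n}(t,r)| .
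\]
We write $[f]_j$ in inequalities that hold for each $(r,y)$. For $j\ge1$, let
\[
\|f\|_j=\sup_{r\in I}\ \sup_{0\le y<\rho(r)}\frac{(\rho(r)-y)^{j-1}}{a(r)^j}\,[f]_{j,r,y}.
\]

\begin{lemma}\label{alg}
Let $f,g$ be symbols of degrees $j,j'$.

i) $[fg]_{j+j'}\le[f]_j[g]_{j'}$, $\ [hf]_j\le\ell[f]_j$, $\ [h\partial_rf]_j\le\ell[f]_j$ and $[\partial_Zf]_j\le j[f]_j$.

ii) If $j,j'\ge1$, then $\|fg\|_{j+j'}\le\|f\|_j\|g\|_{j'}$ and $\|g\,\partial_rf\|_{j+j'}\le6j\|f\|_j\|g\|_{j'}$.

iii) If $F(r)$ is analytic near $r_0$, then $[F-F(r_0)]_0\le C_F\ell$ for small $\ell$. Also $[a^2]_0\le2a(r)$.
\end{lemma}

\begin{proof}
The product estimate in i) follows from the Leibniz rule and the inequality $\binom\alpha{\alpha_1}\le\binom{m+\alpha}{m_1+\alpha_1}$ for $0\le m_1\le m$. The operator $h\partial_r$ raises $m$ by one and lowers $\alpha$ by one, so it leaves $m+\alpha$ unchanged and gains the factor $\ell$. The other two bounds in i) are immediate, and so is the first bound in ii).

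The function $y\mapsto[f]_{j,r,y}$ is a power series with nonnegative coefficients. With $y'=y+(\rho-y)/(j+1)$ we therefore have
\[
[\partial_rf]_{j,r,y}\le\partial_y[f]_{j,r,y}\le\frac{[f]_{j,r,y'}}{y'-y}\le e(j+1)\|f\|_j\frac{a^j}{(\rho-y)^j}.
\]
Together with i), this gives the second bound in ii).

Part iii) follows from Cauchy's estimates. For $a^2$, note that if $r'\in\mathbb C$ and $|r'-r|\le2\rho(r)$, then $|\rho(r')-\rho(r)|\le\rho(r)/2$. Hence $\operatorname{Re}\big(2/\rho(r')\big)\ge1/\rho(r)$, that is, $|a(r')^2|\le a(r)$.
\end{proof}

For a vector symbol $U$ with the parities above, let $[U]_{j,r,y}$ be the sum of the seminorms of $\partial_Z\phi$, $u_\theta$, $\partial_Z\psi$, $\bar\psi$ and $B_\theta$. It also controls the seminorms of $\phi$ and $\psi$. Define $\|U\|_j$ as before, and let $\mathbf X_j$ be the Banach space of vector symbols of degree $j$ with finite norm.

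On a mode $n\ne0$ we have the formal inverse
\begin{equation}\label{inv}
\Delta_h^{-1}=-n^{-2}\sum_{i\ge0}(n^{-2}h^2\partial_rD)^i .
\end{equation}
By Lemma \ref{alg}, $[h^2\partial_rDf]_j\le C\ell^2[f]_j$. So $\partial_Z^2\Delta_h^{-1}=1+O(\ell^2)$ on the nonzero modes, in every seminorm. We apply $\Delta_h^{-1}$ to the first equation of \eqref{sys}, which is odd in $Z$. The system becomes
\begin{equation}\label{abs}
\partial_tU=LU+PU+Q(U,U),
\end{equation}
with $P$ linear and $Q$ bilinear.

\begin{lemma}\label{PQ}
For $j,j'\ge1$,
\[
[PU]_j\le C\ell j[U]_j,\qquad \|Q(U,U')\|_{j+j'}\le Cjj'\|U\|_j\|U'\|_{j'} .
\]
\end{lemma}

\begin{proof}
Write the equations for the five quantities in $[U]_j$. The terms $\hat\nu\partial_Z^2$ and $\hat\eta\partial_Z^2$ belong to $L$. Each term of $P$ has at most one $Z$-derivative acting on these quantities. It also has a factor $h^2$, $h^2\partial_rD$, $\partial_Z^2\Delta_h^{-1}-1$ or $F-F(r_0)$ with $F$ analytic. This gives the first bound.

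For the quadratic term in the third equation of \eqref{sys}, we use the identity
\[
\partial_Z(D\phi\,\partial_Z\psi-\partial_Z\phi\,D\psi)=X_\psi\partial_Z\phi-X_\phi\partial_Z\psi .
\]
The operators $h\partial_r$, $hD$, $\partial_Z\Delta_h^{-1}$, $\partial_Z^2\Delta_h^{-1}$, multiplication by $1/r$ and averaging are bounded in every seminorm, uniformly in $j$. Up to such operators, each term of $Q$ has one of the forms $fg$, $g\,\partial_rf$ or $\partial_Zg\,\partial_rf$. Here one of $f,g$ is controlled by $U$ and the other by $U'$. The second bound now follows from Lemma \ref{alg} i) and ii).
\end{proof}

\subsection{Construction to all orders}
The starting point is the localized channel mode
\[
U^*=a(r)^2e^{\gamma t}(\xi_1\sin Z,\ \xi_2\cos Z,\ \xi_3\cos Z,\ -\xi_4\sin Z).
\]
It solves $\partial_tU^*=LU^*$, and $\|U^*\|_1\le C$ by Lemma \ref{alg} iii). Below, $\partial$ stands for any derivative $\partial_t^i\partial_r^\alpha\partial_Z^k$ with $i\le1$.

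\begin{proposition}\label{formal}
For small $\ell$ and $\sigma$, the system \eqref{sys} has a formal solution $U=\sum_mh^mU_m$ on $\{t\le0,\ r\in I\}$ such that
\begin{gather}
|\partial U_m|\le C_\partial\,\sigma e^{\mu t}a\rho^{-\alpha}\,m!\Big(\frac4{\ell\rho}\Big)^m,\label{gev}\\
|U_0-\sigma U^*|+|\partial_Z(U_0-\sigma U^*)|\le C\sigma a^2e^{\mu t}(\ell+\sigma/\rho).\label{lead}
\end{gather}
\end{proposition}

\begin{proof}
Applied to each coefficient, the right inverses of Lemma \ref{local} define a right inverse $\mathcal G_j$ of $\partial_t-L$. It commutes with $\partial_r$, so $[\mathcal G_jU]_j\le Cj^{-1}[U]_j$. By Lemma \ref{PQ}, $[\mathcal G_jPU]_j\le C\ell[U]_j$. For small $\ell$ the operators $1-\mathcal G_jP$ are therefore invertible on $\mathbf X_j$, uniformly in $j$. Define
\[
U^{(1)}=(1-\mathcal G_1P)^{-1}U^*,\qquad
U^{(j)}=(1-\mathcal G_jP)^{-1}\mathcal G_j\sum_{i=1}^{j-1}Q(U^{(i)},U^{(j-i)})\quad(j\ge2).
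\]
Then, for all $j\geq 1$,
\begin{equation}\label{hier}
(\partial_t-L-P)U^{(j)}=\sum_{i=1}^{j-1}Q(U^{(i)},U^{(j-i)}).
\end{equation}
The numbers $A_j=j\|U^{(j)}\|_j$ satisfy $A_1\le C$ and $A_j\le C\sum_{i=1}^{j-1}A_iA_{j-i}$. Comparison with the Catalan numbers gives $A_j\le C^j$, with a larger $C$. Since $L$ has norm at most $Cj^2$ on $\mathbf X_j$, \eqref{hier} also gives $\|\partial_tU^{(j)}\|_j\le C^j$.

Take $y=\rho/2$ in the definition of the norms and use $a\le\rho$. This yields
\[
|\partial U^{(j)}_m|\le j^k(2C)^je^{j\mu t}a\,(m+\alpha)!\,\ell^{-m}(2/\rho)^{m+\alpha}.
\]
For small $\sigma$, the series $U_m=\sum_j\sigma^jU_m^{(j)}$ thus converges with all derivatives $\partial$. By \eqref{hier}, $U$ solves \eqref{abs}, and hence \eqref{sys}, at each order in $h$. The bound \eqref{gev} follows from $(m+\alpha)!\le2^{m+\alpha}m!\,\alpha!$.

For \eqref{lead}, take $y=0$, where the seminorm sees only $m=\alpha=0$. The Neumann series gives $[U^{(1)}-U^*]_{1,r,0}\le C\ell[U^*]_{1,r,0}\le C\ell a^2$. The terms with $j\ge2$ contribute at most $e^{\mu t}\sum_{j\ge2}j(C\sigma a)^j\rho^{1-j}\le Ce^{\mu t}\sigma^2a^2/\rho$.
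\end{proof}

\section{Nonlinear instability}\label{S3}

From now on $h$ is a small number with $1/h\in\mathbb N$, and $(K,\hat\nu,\hat\eta)$ lies in the neighborhood given by Lemma \ref{local}. In particular $\epsilon\sim h$. Put
\[
\lambda=\ell/96,\qquad\rho_+=\max(\rho,0),\qquad I_0=(r_0-\ell/2,r_0+\ell/2).
\]

\subsection{An exponentially accurate approximate solution}

\begin{lemma}\label{approx}
There are axisymmetric divergence-free fields $V^a=(u^a,B^a)$, defined for $t\le0$, with the following properties. They are smooth in $x$, of class $C^1$ in $t$, $2\pi h$-periodic in $z$, and supported in $\{r\in\bar I\}$. The pair $(v^a,H^a)=(v_0+u^a,H_0+B^a)$ solves \eqref{mhd} with a remainder $\mathcal R=(\mathcal R_1,\mathcal R_2)$ added to the right-hand sides, and for every $k$,
\begin{gather}
|V^a|_k\le C_k\sigma e^{\mu t}\rho_+,\qquad|\partial_r^ku^a_\theta|\le C_k,\label{Va}\\
|\mathcal R|_k\le C_ke^{-\sqrt{2\lambda/h}}\,e^{-\lambda\rho_+/h}.\label{R}
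\end{gather}
For $r\in I_0$,
\begin{equation}\label{prof}
(u^a_r,u^a_\theta,B^a_r,B^a_\theta)=\sigma a^2\Big(e^{\gamma t}(\xi_1\cos Z,\xi_2\cos Z,-\xi_3\sin Z,-\xi_4\sin Z)+O(\ell e^{\mu t})\Big),
\end{equation}
where the implied constant does not depend on $\ell$.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $r\in I$ put
\[
m_*(r)=\frac{4\lambda\rho(r)}h,\qquad\chi_m(r)=\chi\Big(\frac m{m_*(r)}\Big),\qquad U^a=\sum_{m\ge0}\chi_mh^mU_m .
\]
The sum is locally finite, and $|\partial_r^\alpha\chi_m|\le C_\alpha\rho^{-\alpha}$. On the support of $\chi_m$ we have $4mh/(\ell\rho)\le32\lambda/\ell=1/3$. Negative powers of $\rho$ are absorbed by $a^{1/2}$, so \eqref{gev} gives
\begin{equation}\label{term}
|\partial(\chi_mh^mU_m)|\le C_\partial\,\sigma e^{\mu t}e^{-1/(2\rho)}3^{-m}.
\end{equation}
For $m\ge1$ the same bound holds with an extra factor $Cmh$, because $m!(4h/(\ell\rho))^m\le3^{1-m}\cdot4mh/(\ell\rho)$. Hence $U^a$ extends smoothly by zero outside $I$, and $|\partial(U^a-U_0)|\le C_\partial\sigma he^{\mu t}$. Define $V^a$ from $U^a$ by \eqref{pot}. Then \eqref{Va} follows from \eqref{term}. The expansion \eqref{prof} follows from \eqref{lead}, once $\sigma$ and $h$ are small in terms of $\ell$.

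The system \eqref{sys} is a quadratic differential system whose coefficients are polynomials in $h$ of degree at most four. Insert $U^a$ and expand in the terms $\chi_mh^mU_m$. Fix $r\in I$. In the terms of total degree less than $m_*(r)$ in $h$, all cutoffs equal $1$ near $r$. These terms cancel, because $U$ is a formal solution. By \eqref{term}, the sum of the other terms, and each of its derivatives in $(r,Z)$, is bounded by a constant times
\[
e^{-1/(2\rho)}\sum_{m+m'\ge m_*-4}3^{-m-m'}\le C\exp\Big(-\frac1{2\rho}-\frac{2\lambda\rho}h\Big)\le Ce^{-\sqrt{2\lambda/h}}e^{-\lambda\rho/h}.
\]

This gives \eqref{R} for the induction equation and the azimuthal momentum equation. Since $\mathcal M_z$ is odd in $Z$, we can define the pressure by $\partial_Zq=-h\mathcal M_z$ and $\partial_r\bar q=-\overline{\mathcal M_r}$. The vertical remainder is then zero. The radial remainder $\mathcal M_r+\partial_rq$ has zero average, and its $Z$-derivative is the error in the first equation of \eqref{sys}. So it satisfies \eqref{R} too.
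\end{proof}

\subsection{Weighted energy estimates}
We use the standard local theory. In case (I), smooth divergence-free data tangent to $\partial\Omega$ give a unique smooth solution, which continues as long as its $H^4$ norm is bounded \cite{Se}. In case (D), smooth divergence-free data satisfying the boundary conditions give a unique strong solution in $C_tH^1\cap L^2_tH^2\cap H^1_tL^2$, which continues as long as its $H^1$ norm is bounded \cite{ST}. We also use the div-curl estimate \cite{BB}
\begin{equation}\label{dc}
\|f\|_{H^{i+1}}\le C_{\Omega,i}\big(\|\curl f\|_{H^i}+\|\dv f\|_{H^i}+\|f\|_{H^i}\big)\quad\text{if }f\cdot\n|_{\partial\Omega}=0 .
\end{equation}

\begin{proposition}\label{stab}
Let $\ell$, then $\sigma$, then $h$ be small. In case \textup{(D)}, assume that $\epsilon^M\le\nu,\eta\le M\epsilon^2$. There is $c_1>0$ such that for $0<T\le c_1h^{-1/2}$, the solution of \eqref{mhd} with $(v,H)(-T)=(v^a,H^a)(-T)$ exists on $[-T,0]$. The difference $W=(w,g)=(v-v^a,H-H^a)$ satisfies
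\[
\sup_{-T\le t\le0}\|W\|_{H^1}^2+\int_{-T}^0\|W\|_{H^2}^2dt\le e^{-c_1/\sqrt h}.
\]
\end{proposition}

\begin{proof}
By uniqueness, $W$ is axisymmetric and $2\pi h$-periodic in $z$. It satisfies the homogeneous boundary conditions and
\begin{equation}\label{W}
\partial_tw+\nabla q-\nu\Delta w=\mathcal A_1+\mathcal N_1-\mathcal R_1,\qquad
\partial_tg-\eta\Delta g=\mathcal A_2+\mathcal N_2-\mathcal R_2,
\end{equation}
where
\begin{align*}
\mathcal A_1&=H^a\cdot\nabla g-v^a\cdot\nabla w+g\cdot\nabla H^a-w\cdot\nabla v^a,&\mathcal N_1&=g\cdot\nabla g-w\cdot\nabla w,\\
\mathcal A_2&=H^a\cdot\nabla w-v^a\cdot\nabla g+g\cdot\nabla v^a-w\cdot\nabla H^a,&\mathcal N_2&=g\cdot\nabla w-w\cdot\nabla g .
\end{align*}

\smallskip\noindent\textbf{Step 1. The weight and the energy.}
Fix a smooth function $\mathfrak m$ with $0\le\mathfrak m'\le1$, $\mathfrak m(y)=1$ for $y\le0$, and $\mathfrak m(y)=y$ for $y\ge2$. Put
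\[
\varrho=h\,\mathfrak m(\rho/h),\qquad\Theta=\exp\big(\lambda(1-e^{\mu t})\varrho/h\big),\qquad N=e^{\mu t}\varrho/h .
\]
Then $\max(h,\rho_+)\le\varrho\le\rho_++h$, $|\varrho'|\le2\ell$, and $|\varrho^{(i)}|\le C_ih^{1-i}$ for $i\ge1$. Outside $I$ we have $\Theta\le2$ and $N\le1$. The key identity is
\[
\partial_t\Theta=-\lambda\mu N\Theta .
\]
By \eqref{Va} and \eqref{R}, for each $i$,
\begin{equation}\label{coef}
|V^a|_i\le C_i\sigma hN,\qquad|\nabla(v^a,H^a)|_i\le C_i(1+\sigma N),\qquad\Theta|\mathcal R|_i\le C_ie^{-\sqrt{2\lambda/h}}.
\end{equation}

In case (I), set $k=4$, $k'=2$, $d=0$ and $\zeta\equiv1$. In case (D), set $k=k'=1$ and $d=\min(\nu,\eta)$, so that $ch^M\le d\le Ch^2$, and take a radial cutoff $0\le\zeta\le1$ that equals $1$ on $I$ and vanishes near the walls. Let $Y$ be the list consisting of $\bar W$ and the fields
\[
Y_\alpha=(Y^1_\alpha,Y^2_\alpha)=(h\partial_x)^\alpha(h\curl w,\,h\curl g),\qquad|\alpha|\le k-1 .
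\]
Define
\begin{gather*}
E=\|W\|^2+\|\zeta\Theta Y\|^2+d^3\|\curl W\|^2,\\
\mathcal K=\|N^{1/2}\zeta\Theta Y\|^2,\qquad\mathcal D=\nu\|\curl w\|^2+\eta\|\curl g\|^2 .
\end{gather*}
Since $E(-T)=0$, we may work on the maximal interval on which the solution exists and
\begin{equation}\label{boot}
E\le h^{12M}.
\end{equation}
In case (D) this implies $E\le Cd^{12}$ and $\|W\|_{H^1}^2\le Cd^{-3}E\le Cd^9$.

\smallskip\noindent\textbf{Step 2. Weighted elliptic estimates.}
Let $\vartheta=\Theta$ or $\vartheta=(\varrho/h)^{1/2}\Theta$. We claim that
\begin{equation}\label{ell}
\big\|\zeta\vartheta|W|_k\big\|\le C\big(\|\zeta\vartheta Y\|+\|W\|\big).
\end{equation}
Both weights satisfy $|h\nabla\vartheta|\le2\ell\vartheta$ and $|\vartheta|_i\le C_i\vartheta$, and $\vartheta\le2$ on the support of $\nabla\zeta$. Apply \eqref{dc} with $i=0$ to $f=\zeta\vartheta w$. This gives
\[
\|h\nabla f\|\le C_{\Omega,0}\big(\|\zeta\vartheta h\curl w\|+(4\ell+h)\|f\|\big)+C\|w\| .
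\]
Since $f$ is $2\pi h$-periodic in $z$, we also have $\|f\|\le\|\zeta\vartheta\bar w\|+\|h\partial_zf\|$. For $\ell$ and $h$ small in terms of $C_{\Omega,0}$, these two inequalities bound $\|\zeta\vartheta|w|_1\|$ as claimed. The same argument applies to $g$.

In case (I), apply \eqref{dc} with $i=1,2,3$ to $\vartheta w$ and $\vartheta g$, and multiply by $h^{i+1}$. We get $\|\vartheta|W|_{i+1}\|\le C(\|\vartheta Y\|+\|\vartheta|W|_i\|)$, and \eqref{ell} follows by induction.

Using \eqref{ell} for both weights, we conclude that
\begin{equation}\label{key}
\int_\Omega(1+\sigma N)\Big(|W|^2+\zeta^2\Theta^2\big(|W|_k^2+|Y|^2\big)\Big)dx\le C(E+\sigma\mathcal K).
\end{equation}

\smallskip\noindent\textbf{Step 3. Unweighted estimates.}
Test \eqref{W} with $W$. The pressure and the transport terms drop out, and \eqref{coef} and \eqref{key} give
\begin{equation}\label{e1}
\frac12\frac d{dt}\|W\|^2+\mathcal D\le C(E+\sigma\mathcal K)+\|\mathcal R\|^2 .
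\end{equation}
In case (D) we also test with $-(\mathcal P\Delta w,\Delta g)$, where $\mathcal P$ is the Leray projection. Elliptic regularity gives $\|W\|_{H^2}\le C(\|\mathcal P\Delta w\|+\|\Delta g\|+\|W\|)$. Moreover $\|\mathcal A\|\le C(\|\curl W\|+h^{-1}\|W\|)$ and $\|\mathcal N\|\le C\|W\|_{H^1}\|W\|_{H^2}$. Hence
\[
\frac d{dt}\|\curl W\|^2+cd\|W\|_{H^2}^2\le\frac Cd\Big(\|\curl W\|^2+h^{-2}\|W\|^2+\|\mathcal R\|^2+\|W\|_{H^1}^2\|W\|_{H^2}^2\Big).
\]
The last term is absorbed on the left, by \eqref{boot}. Multiplying by $d^3$, we obtain
\begin{equation}\label{e2}
\frac d{dt}\big(d^3\|\curl W\|^2\big)+cd^4\|W\|_{H^2}^2\le Cd\,\mathcal D+CE+C\|\mathcal R\|^2 .
\end{equation}

\smallskip\noindent\textbf{Step 4. Weighted estimates.}
Applying $(h\partial_x)^\alpha h\curl$ to \eqref{W} gives
\begin{align*}
(\partial_t+v\cdot\nabla-\nu\Delta)Y^1_\alpha-H\cdot\nabla Y^2_\alpha&=\mathcal C^1_\alpha,\\
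(\partial_t+v\cdot\nabla-\eta\Delta)Y^2_\alpha-H\cdot\nabla Y^1_\alpha&=\mathcal C^2_\alpha .
\end{align*}
In each linear term of $\mathcal C_\alpha$, at least one derivative falls on $(v^a,H^a)$. In each quadratic term, both factors are differentiated and the total order is at most $k+1$. So \eqref{coef} gives
\begin{equation}\label{src}
|\mathcal C_\alpha|\le C(1+\sigma N)|W|_k+Ch^{-1}|W|_{k'}|W|_k+C|\mathcal R|_k .
\end{equation}
The right-hand sides of \eqref{W} obey the same bound. Indeed, $v_0\cdot\nabla f=\omega\,\e_z\times f$ for an axisymmetric field $f$, while $|H_0|\le Ch$ and $|V^a|\le C\sigma hN$.

Test the equations for $Y_\alpha$ with $\zeta^2\Theta^2Y_\alpha$, and test \eqref{W} with $\zeta^2\Theta^2\bar W$. In case (D) this is legitimate because $\zeta$ vanishes near the walls, $Y\in L^2_tH^1$ and $\partial_tY\in L^2_tH^{-1}$. The pressure drops out, since $\bar w_r=0$ and so $\zeta^2\Theta^2\bar w$ is divergence free and tangent to the walls. The sources are estimated by \eqref{src} and \eqref{key}.

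The transport terms equal
\[
-\int_\Omega\partial_r(\zeta^2\Theta^2)\Big(\tfrac12v_r|Y_\alpha|^2-H_rY^1_\alpha\cdot Y^2_\alpha\Big)dx .
\]
Here $|\partial_r(\zeta^2\Theta^2)|\le Ch^{-1}\zeta\Theta^2$ and $|v_r|+|H_r|\le C\sigma hN\zeta+C|W|$.

For the diffusion terms we use
\[
-\int_\Omega\zeta^2\Theta^2f\cdot\Delta f\,dx=\|\nabla(\zeta\Theta f)\|^2-\int_\Omega|\nabla(\zeta\Theta)|^2|f|^2dx .
\]
Since $|\nabla(\zeta\Theta)|^2\le Ch^{-2}\zeta^2\Theta^2+C$ and $\nu,\eta\le Ch^2$, the last integrals contribute at most $CE+Ch^2\mathcal D$. Altogether,
\begin{multline}\label{e3}
\frac12\frac d{dt}\|\zeta\Theta Y\|^2+\lambda\mu\mathcal K+d\|\nabla(\zeta\Theta Y)\|^2\\
\le C(E+\sigma\mathcal K)+Ch^2\mathcal D+Ce^{-2\sqrt{2\lambda/h}}+C\mathcal T,
\end{multline}
where $\mathcal T=h^{-1}\int_\Omega\zeta\Theta^2|W|_{k'}|W|_k|Y|\,dx$.

In case (I), the Sobolev inequality, \eqref{ell} and \eqref{boot} give
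\[
\mathcal T\le Ch^{-1}\|W\|_{H^4}E\le Ch^{-5}E^{3/2}\le CE .
\]
In case (D), we have $h^{-1}\le Cd^{-1/2}$ and $\|\Theta|W|_1\|\le CE^{1/2}+C\|W\|_{H^1}\le Cd^{9/2}$. Therefore
\[
\mathcal T\le h^{-1}\big\||W|_1\big\|_{L^3}\big\|\Theta|W|_1\big\|\,\|\zeta\Theta Y\|_{L^6}\le Cd^4\|W\|_{H^2}\|\nabla(\zeta\Theta Y)\| .
\]
For small $h$, this is absorbed by the dissipation in \eqref{e2} and \eqref{e3}.

\smallskip\noindent\textbf{Step 5. Conclusion.}
Add \eqref{e1}, \eqref{e3} and, in case (D), half of \eqref{e2}. The constants do not depend on $\sigma$, so we can fix $\sigma$ such that $\lambda\mu\mathcal K$ absorbs all terms $C\sigma\mathcal K$. For small $h$ we obtain
\[
\frac{dE}{dt}+cd^4\|W\|_{H^2}^2\le C_1E+Ce^{-2\sqrt{2\lambda/h}},
\]
with $C_1\ge2$. Let $c_1=\sqrt{2\lambda}/C_1$. For $T\le c_1h^{-1/2}$, Gronwall's inequality yields
\[
E(t)+cd^4\int_{-T}^t\|W\|_{H^2}^2dt'\le Ce^{-\sqrt{2\lambda/h}}.
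\]
This improves \eqref{boot}. Up to powers of $h$, $E$ controls $\|W\|_{H^4}^2$ in case (I) and $\|W\|_{H^1}^2$ in case (D). Hence the solution exists up to $t=0$ and satisfies the stated bound.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
The point $(\nu/\epsilon^2,\eta/\epsilon^2)$ lies in the compact set $[0,M]^2$. So it suffices to prove the theorem when this point lies in some neighborhood of a given $(\nu_*,\eta_*)$. Take $K_0,\mu$ from Lemma \ref{local}, and let $1/h=\lceil K_0/\epsilon\rceil$. Then $K\to K_0$ as $\epsilon\to0$, and the results above apply.

Let $T=\mu^{-1}(s+2)|\ln\delta|$. Since $|\ln\delta|\le\epsilon^{-1/3}$, we have $T\le c_1h^{-1/2}$ for $\epsilon\le\epsilon_s$. Take the solution of Proposition \ref{stab} on $[-T,0]$; translating time by $T$ gives the solution in the theorem. Its energy is bounded, and by \eqref{Va},
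\[
\|(v-v_0,H-H_0)(-T)\|_{H^s}\le C_sh^{-s}e^{-\mu T}\le C_s\epsilon^{-s}\delta^{s+2}\le\delta .
\]

For $-1\le t\le0$, it follows from \eqref{prof}, \eqref{xi} and Proposition \ref{stab} that
\[
\|v-\bar v\|\ge c\sigma,\qquad\|H-\bar H\|\ge c\sigma,
\]
provided $\ell$ and then $h$ are small. Since $v_0$ does not depend on $z$, this proves i). By periodicity, $\|\partial_zv\|\ge h^{-1}\|v-\bar v\|$, and likewise for $H$. This proves iii).

For ii), we use the balance of angular momentum. Since $\nu\Delta v_0=0$,
\[
\partial_t(rv_\theta)+\dv(rv_\theta v-rH_\theta H)=\nu r(\Delta u)_\theta .
\]
Integrate over $\{r>r_*\}$ and use $\bar u_r=0$:
\begin{equation}\label{flux}
\frac d{dt}\int_{\{r>r_*\}}rv_\theta\,dx=4\pi^2r_*^2\,\overline{(u_ru_\theta-B_rB_\theta)}(t,r_*)+\nu\int_{\{r>r_*\}}r\,\partial_rDu_\theta\,dx .
\end{equation}
By \eqref{Va}, the last term is at most $C\nu(1+\|w\|_{H^2})$ in absolute value. Its time integral tends to zero with $h$. By the trace theorem, replacing $(u,B)$ by $V^a$ in the first term changes the time integral by at most $CT\sup_t\|W\|_{H^1}$, which also tends to zero. Finally, \eqref{prof} and \eqref{xi} give
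\[
\int_{-T}^0\overline{(u^a_ru^a_\theta-B^a_rB^a_\theta)}(t,r_*)\,dt\ge\sigma^2a(r_*)^4\Big(\frac{1-e^{-2\gamma T}}{4S}-C\ell\Big),
\]
with $C$ independent of $\ell$. For small $\ell$ and $\epsilon$, the right-hand side is at least $\sigma^2a(r_*)^4/(8S)$, which is bounded below on $I_0$. This proves the first inequality in ii). On $\{r<r_*\}$ the flux term in \eqref{flux} changes sign, which gives the second.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Choose $b\in C_c^\infty(R_1,R_2)$ with $b=1$ near $r_0$ and $\int rb\,dr=0$. Let $\epsilon=\delta/(2+\|b\,\e_z\|_{H^s})$, and apply Theorem \ref{main} with $\epsilon$ in place of $\delta$. The perturbation $B^a_z=-hD\psi^a$ is supported in $\{r\in\bar I\}$ and has zero flux.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Since $\omega_2>0$, condition \eqref{VC} holds at every radius. Apply Theorem \ref{main} with $\delta=\epsilon=\kappa^{1/2}$. One of $\nu,\eta$ equals $\epsilon^2$, so iii) gives the bound on the dissipation.
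\end{proof}

\section{Sharpness and comparison with linear theory}\label{S4}

\begin{proof}[Proof of Theorem \ref{converse}]
Let $\tau(t,x)\in[R_1,R_2]$ be the initial radius of the particle located at $x$. That is, $(\partial_t+v\cdot\nabla)\tau=0$ and $\tau(0)=r$. The induction equation and axisymmetry give
\[
(\partial_t+v\cdot\nabla)(H\cdot\nabla\tau)=0,\qquad(\partial_t+v\cdot\nabla)(rv_\theta)=H\cdot\nabla(rH_\theta).
\]
In particular, $\|H\cdot\nabla\tau\|=\|H_r(0)\|$ at all times. Define
\begin{gather*}
G(r,\tau)=\int_r^\tau(y^2-r^2)\,\omega(y)\omega'(y)\,dy,\\
\mathcal H=\int_\Omega\Big(\tfrac12|v-r\omega(\tau)\e_\theta|^2+\tfrac12|H|^2+G(r,\tau)\Big)dx .
\end{gather*}
Let $f'(y)=y^2\omega(y)\omega'(y)$. Up to a constant, $\mathcal H$ equals
\[
\frac12\|(v,H)\|^2+\int_\Omega f(\tau)\,dx-\int_\Omega rv_\theta\,\omega(\tau)\,dx .
\]
The first two terms are conserved. Hence
\begin{equation}\label{dH}
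\frac{d\mathcal H}{dt}=\int_\Omega rH_\theta\,\omega'(\tau)\,H\cdot\nabla\tau\,dx\le C\|H_r(0)\|\,\|H\| .
\end{equation}
By assumption $0\le\omega'\le C$, so $|y^2-r^2|\ge c|\omega(y)-\omega(r)|$. Since $\omega\ge c$, it follows that
\[
G(r,\tau)\ge c\int_r^\tau\big(\omega(y)-\omega(r)\big)\omega'(y)\,dy=\frac c2\big(\omega(\tau)-\omega(r)\big)^2 .
\]
Therefore $\|(v-v_0,H)\|^2\le C\mathcal H$, while $\mathcal H(0)=\frac12\|(v-v_0,H)(0)\|^2$. By \eqref{dH}, $\mathcal H(t)^{1/2}\le\mathcal H(0)^{1/2}+Ct\|H_r(0)\|$. This proves the theorem.
\end{proof}

\begin{remark}\label{rem1}
Suppose that $\Upsilon=r^{-3}\partial_r(r^4\omega^2)>0$ on $[R_1,R_2]$. The ideal axisymmetric equations linearized at $(v_0,0)$ decouple. The velocity conserves $\int_\Omega(u_r^2+u_z^2+4\omega^2\Upsilon^{-1}u_\theta^2)\,dx$. The components $B_r,B_z$ are constant in time, and $\partial_tB_\theta=r\omega'B_r$. So linearized solutions grow at most linearly in $L^2$, for either sign of $\omega'$. Theorem \ref{converse} shows that the nonlinear equations obey this bound when $\omega'\ge0$. Corollary \ref{cor1} shows that they violate it for the Keplerian flow.
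\end{remark}

\begin{remark}\label{rem2}
Let $\Lambda=\frac12\max|r\omega'|$ be the largest value of the Oort constant; compare \cite{BH92}. In both cases (I) and (D), the energy identity for $(u,H)$ gives
\[
\frac12\frac d{dt}\|(u,H)\|^2\le-\int_\Omega r\omega'(u_ru_\theta-H_rH_\theta)\,dx\le\Lambda\|(u,H)\|^2 .
\]
A perturbation of $(v_0,0)$ of size $\epsilon$ therefore needs time at least $\Lambda^{-1}|\ln\epsilon|-C$ to reach order one.

For the ideal Keplerian flow the factor $\Lambda^{-1}$ is optimal. Choose $K_0$ so that $\beta_0^2=\frac{15}{16}\omega_0^2$. Then \eqref{det} is negative for $0<\gamma<\frac34\omega_0$. Taking $r_0$ near $R_1$, we can thus choose $\mu$ in Lemma \ref{local} as close to $\Lambda$ as we wish. With $T=\mu^{-1}|\ln\epsilon|$, the solution of Proposition \ref{stab} starts at distance $O(\epsilon)$ from $(v_0,0)$ in $L^2$. It satisfies i) and ii), with $c_0$ depending on the choice of $r_0$ and $\mu$.
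\end{remark}

\end{document}
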